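\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\bX}{\bm{X}}
\newcommand{\bY}{\bm{Y}}
\newcommand{\bZ}{\bm{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{The Recovery Threshold on Lattices with Power-Law Interactions\\
via Vanishing Side Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of hidden labels on $\Z^d$ from noisy pairwise measurements, with no
measurements of individual labels. This setting includes spatial block models with any number
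of communities and spin glasses on the Nishimori line. It has been open whether recovery
begins at the point where information flows in from infinity, whether it is efficient down to
that point, and what happens at the threshold itself. We settle these questions for all
summable interactions that decay no faster than $\|x\|^{-d-\alpha}$ for some $\alpha<d$. The
thresholds coincide. At every signal strength the minimum mean-squared error has a limit,
which a spectral algorithm attains to any fixed accuracy in time nearly linear in the size of
the input. Recovery is impossible at the threshold, where correlations obey a power-law bound.
The proofs use the I-MMSE relation to remove a small amount of side information, and then merge
eigenspaces of posterior correlation matrices across scales. Interactions of finite range are
not covered.
\end{abstract}

\section{Introduction}

Many networks are embedded in space, and two nodes are less likely to interact when they are
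far apart. A basic task is to recover hidden node labels from these interactions. The task is
called community detection when the labels are group memberships, and synchronization when they
are signs or phases. In statistical physics, the posterior distribution of the labels is a spin
glass on its Nishimori line \cite{nishimori}.

A standard model has independent labels at the sites of $\Z^d$ and one noisy measurement for
each pair $\{x,y\}$. The strength of this measurement is $tJ(x-y)$, where $J$ is a fixed kernel
and $t\ge0$. The model is typically invariant under a global relabeling. The aim is therefore
to estimate how the labels of distant sites are related.

One line of work gives separate conditions for success and for failure. Recovery is possible
for large $t$ on grids and on Euclidean random graphs \cite{ammss,garban,abs}, and it is
impossible when an associated percolation is subcritical \cite{pw,ab}. For Ising spins on $\Z$
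with $J(x)=|x|^{-1-\alpha}$, Okuyama and Ohzeki \cite{oo} obtain an ordered phase when
$\alpha<1/2$. Abbe, Baccelli and Sankararaman \cite{abs} show that recovery requires
\emph{information flow from infinity}: the labels outside a large ball must be informative
about the label at its center. They ask whether the converse holds. Without geometry the
analogous converse is false (see \cite{gu}), and with five or more communities efficient
algorithms are believed to stop short of the threshold \cite{decelle}.

A second line of work obtains sharp results by giving the estimator extra data. El Alaoui and
Montanari \cite{em} show that local algorithms are nearly optimal on amenable graphs once a
small fraction of the labels is revealed. For $\pm1$ labels, El Alaoui \cite{elalaoui} instead
adds weak Gaussian measurements of large range, which preserve the symmetry. Under a regularity
assumption on the free energy, he obtains an efficient algorithm down to a threshold that he
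conjectures to be the true one. We know of no result of this kind that works without extra
data, and none that describes a noisy lattice model at its threshold.

\subsection{Our Contributions}

We resolve these questions for kernels with a power-law tail $\|x\|^{-d-\alpha}$, where
$0<\alpha<d$. The tail may be arbitrarily weak compared with the short-range part of the kernel.
The results hold in every dimension, for every bounded centered label distribution, and for both
Gaussian and sparse graph measurements.

\begin{itemize}
\item There is a single threshold $t_c$ for weak recovery, for efficient weak recovery, for
recovery with vanishing side information, and for information flow from infinity. This gives a
positive answer to the lattice form of the question in \cite{abs} for these kernels.
\item The limiting minimum mean-squared error (MMSE) exists for every $t$. On a sparse graph
with $n$ nodes it is attained to any fixed accuracy in $O(n\log n)$ operations, for any number
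of communities.
\item Weak recovery is impossible at $t=t_c$. In the Gaussian model, the root mean square
correlation in a box of side $L$ is at most $L^{-(d-\alpha)/2}$ up to a logarithm.
\end{itemize}
In particular, the Ising spin glass on $\Z$ has a phase transition on the Nishimori line for all
$0<\alpha<1$. The same is true of its Potts, XY and Heisenberg versions.

\subsection{Overview of Approach}

We start from an idea of Reeves, Mayya and Volfovsky \cite{rmv}. To analyze mean-field block
models, they add a weak Gaussian observation of each label. This observation breaks the symmetry
at almost no cost in mutual information, and the I-MMSE relation turns comparisons of mutual
information into comparisons of estimation error. Their measure of performance is the MMSE
matrix, with the system size sent to infinity before the side information is sent to zero.

We use the same double limit. Our task is to show that the performance it describes can be
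reached with no side information at all. The first step applies the I-MMSE relation with respect
to a small part of the pairwise data. It shows that cheap side information cannot change the
posterior correlation matrix inside most cells of a fixed size. The leading eigenspace of that
matrix therefore captures the labels in the cell, up to an unknown linear map.

The second step aligns the cells. Eigenspaces of neighboring cells are merged, at each dyadic
scale, by a spectral computation of bounded size. The fraction of the signal lost at scale
$\ell$ is $O(\ell^{-(d-\alpha)/2})$. This is summable exactly when $\alpha<d$, and the bound
needs no independence between cells. Summability gives a finite-size criterion for recovery,
and that criterion yields the statements at $t_c$.

Arguments of this shape go back to Dyson \cite{dyson} for ferromagnets, and to Newman and
Schulman \cite{ns}, Berger \cite{berger} and Hutchcroft \cite{hutchcroft} for long-range
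percolation. Those proofs rely on correlation inequalities or on clusters, and neither is
available in the usual form for a spin glass. Here eigenspaces replace clusters, and eigenvalues
replace cluster sizes. The first step is related to the pinning argument of Montanari
\cite{montanari}.

\subsection{Notation}

We write $\|x\|$ for the maximum norm on $\Z^d$ and the Euclidean norm on $\R^m$. The box
$\Lambda=\Lambda_L=\{0,\dots,L-1\}^d$ has $n=L^d$ sites. Projections are orthogonal, and
$\preceq$ is the Loewner order. The letter $C$ denotes constants that depend only on $d$,
$\alpha$ and the parameters $m,b$ below, and that may change from line to line.

\section{Definitions}

\subsection{Labels and Observations}

The labels $(X_x)_{x\in\Z^d}$ are i.i.d.\ vectors in $\R^m$. They have mean zero, invertible
covariance $\Sigma$, and norm at most $b$. We put $U_{xy}=\langle X_x,X_y\rangle$. Given the
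labels, each unordered pair of distinct sites carries an independent process $Y_{xy}(\cdot)$ of
one of two types.
\begin{itemize}
\item \emph{Gaussian model:} $Y_{xy}$ is a Brownian motion with drift $U_{xy}$.
\item \emph{Poisson model:} $Y_{xy}$ is a Poisson process of rate $1+\varsigma U_{xy}$. The sign
$\varsigma\in\{\pm1\}$ is fixed, and the rates are assumed to be nonnegative.
\end{itemize}
At signal strength $t$, we observe $Y_{xy}(tJ(x-y))$. Given this value, the law of the path up to
time $tJ(x-y)$ does not depend on the labels. An estimator can simulate the path, so we treat it
as observed. We write $\bY^t$ for the observations on pairs inside $\Lambda$, and $\bX$ for the
$n\times m$ matrix of labels in $\Lambda$.

With uniform $\pm1$ labels, the Gaussian model is the Ising spin glass on the Nishimori line.
The Poisson model is a multigraph of bounded average degree. It contains the spatial version of
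every degree-balanced block model in \cite{rmv} whose matrix $R$ is definite. To see this, take
the labels to be $|R|^{1/2}$ times the whitened labels of that paper.

\subsection{Measures of Performance}

The posterior correlation matrix and its mean square are
\[
K_L=\E[\bX\bX^T\mid \bY^t],\qquad q_L(t)=\frac1{n^2}\E\|K_L\|_F^2 .
\]
The normalized MMSE for estimating $\bX\bX^T$ is $\|\Sigma\|_F^2-q_L(t)+o(1)$. We say that
\emph{weak recovery is possible} if $\limsup_L q_L(t)>0$. For Ising spins, $q_L$ is the
Edwards--Anderson long-range order parameter with free boundary conditions.

Let $\kappa_1\ge\kappa_2\ge\dots$ be the eigenvalues of $K_L$, extended by zeros. Define
\begin{equation}\label{eq:rho}
\rho_{L,r}(t)=\frac1n\E[\kappa_1+\dots+\kappa_r]=\max_P\frac1n\E\|P\bX\|_F^2,
\qquad \rho_L=\rho_{L,m}.
\end{equation}
The maximum is over projections $P$ of rank at most $r$ that are determined by the data. It is
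attained by the projection onto the leading eigenvectors of $K_L$.

\subsection{Side Information}

Following \cite{rmv}, let $\bZ^h=\sqrt h\,\bX+\bm N$, where $\bm N$ has independent standard
Gaussian entries. Define
\[
Q_L(t,h)=\frac1n\E[M^TM],\qquad M=\E[\bX\mid\bY^t,\bZ^h].
\]
Then $\Sigma-Q_L$ is the MMSE matrix. Additional data can only increase the second moment of a
posterior mean. By martingale convergence, $Q_L(t,h)$ therefore converges to its infinite-volume
counterpart $Q(t,h)$. The limit $Q(t,0+)$ exists by monotonicity in $h$.

Information flow from infinity is measured by the decreasing limit
\[
\theta(t)=\lim_{k\to\infty}\theta_k(t),\qquad
\theta_k(t)=\E\big\|\E[X_0\mid \text{all observations},\,(X_y)_{\|y\|>k}]\big\|^2 .
\]
For Ising spins, $\theta$ is the spontaneous magnetization.

\section{Formulas for the MMSE}\label{sec:formulas}

The following condition is in force throughout. A constant factor in its lower bound can be
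absorbed into $t$.

\begin{assumption}[Power-Law Tail]
The kernel $J$ is symmetric and summable. For some $\alpha\in(0,d)$, it satisfies
$J(x)\ge\|x\|^{-d-\alpha}$ for all $x\ne0$.
\end{assumption}

Our first result expresses the large-$L$ limit in terms of finite boxes, and shows that the
limit can be attained efficiently. Put $\beta=d(d-\alpha)/(3d+\alpha)$.

\begin{theorem}\label{thm:limit}
For every $t\ge0$ the limits $q(t)=\lim_Lq_L(t)$ and $\rho(t)=\lim_L\rho_L(t)$ exist, and
$\rho(t)^2/m\le q(t)\le\rho(t)^2$. For $t>0$,
\begin{equation}\label{eq:formula}
\rho(t)=\sup_{\ell\ge1}\Big\{\rho_\ell(t)-C(1+t^{-1/2})\,\ell^{-\beta}\Big\}.
\end{equation}
The function $\rho$ is nondecreasing and left-continuous, and $\rho(t)\to\tr\Sigma$ as
$t\to\infty$.

Moreover, for each $t$ and $\eps>0$ there is a randomized estimator $\widehat K$ of rank at most
$m$ such that
\[
\limsup_{L\to\infty}\frac1{n^2}\E\|\widehat K-K_L\|_F^2\le\eps .
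\]
If the labels take finitely many values, a factorization of $\widehat K$ can be computed in
$O(n\log n)$ expected arithmetic operations in the Poisson model, and in $O(n^2)$ operations in
the Gaussian model.
\end{theorem}

The excess mean-squared error of $\widehat K$ over the Bayes estimator is thus at most $\eps$.
The algorithm has a block size that depends on $\eps$ and on the model, but not on $L$. We do not
bound this block size.

The next result identifies these limits with the quantities defined through side information.

\begin{theorem}\label{thm:side}
For every $t\ge0$,
\[
\rho(t)\le\tr Q(t,0+)\le\rho(t+),\qquad \rho(t)\le\theta(t)\le\rho(t+).
\]
At every continuity point of $\rho$, and hence for all but countably many $t$,
\[
q(t)=\|Q(t,0+)\|_F^2 .
\]
\end{theorem}

\section{Implications for Weak Recovery}\label{sec:weak}

Define $t_c=\sup\{t\ge0:\rho(t)=0\}$. For a general label distribution, nearby observations can
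be informative about a single label, and $t_c$ may be zero. The next condition rules this out.
It holds for the symmetric block model and for Ising, Potts, XY and Heisenberg spins.

\begin{assumption}[Symmetry]\label{as:sym}
The law of $X_0$ is invariant under a group of orthogonal maps that has no nonzero common fixed
vector.
\end{assumption}

\begin{theorem}[Weak Recovery]\label{thm:weak}
We have $t_c<\infty$. Under Assumption~\ref{as:sym} we also have $t_c>0$. Furthermore:
\begin{enumerate}[(a)]
\item Weak recovery is possible if and only if $t>t_c$. In that case the estimator of
Theorem~\ref{thm:limit} achieves it once $\eps$ is small enough.
\item Both $\theta(t)$ and $\tr Q(t,0+)$ vanish for $t<t_c$ and are positive for $t>t_c$.
\end{enumerate}
\end{theorem}

The absence of order at and below the threshold can be quantified.

\begin{theorem}\label{thm:critical}
Suppose that $t_c>0$. The following hold with a constant $C'$ that depends only on
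$d,\alpha,m,b$ and $t_c$.
\begin{enumerate}[(a)]
\item For $t\le t_c$, we have $q_L(t)\le C'L^{-\beta}$.
\item For $t<t_c$ and $h>0$,
\[
\tr Q(t,h)\le C\,\min\{1,t_c-t\}^{-d/(d+\alpha)}\;h^{(d-\alpha)/(d+\alpha)} .
\]
\item In the Gaussian model, for $t\le t_c$ and $r\ge1$,
\[
\E[\kappa_1+\dots+\kappa_r]\le C'\sqrt r\,L^{(d+\alpha)/2},\qquad
\frac1n\E\|K_L\|_F\le C'L^{-(d-\alpha)/2}\log(2L).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (c) corresponds to a mean square correlation of order $L^{-(d-\alpha)}$. Hutchcroft
\cite{hutchcroft} proved an upper bound with the same exponent for the two-point function of
critical long-range percolation. We do not prove matching lower bounds.
\end{remark}

\section{Main Steps in Proof}\label{sec:steps}

This section proves the two estimates on which all the results rest. The first aligns local
estimators across scales. The second removes side information.

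\subsection{Layers of Observations}

Fix a partition of $\Lambda$ into \emph{blocks} of at most $a$ sites each. Observations inside a
block may already have been used, so we rely only on pairs that join different blocks. Let $D$
be the block-diagonal part of $\bX\bX^T$, and let $G=\bX\bX^T-D$. Then $0\preceq D\preceq ab^2I$.
The \emph{score} of a projection $P$ is
\[
V(P)=\tr(PG)\le\|P\bX\|_F^2 .
\]
It is additive over direct sums of projections.

A \emph{layer of duration $\tau$} on a set $A\subset\Lambda$ consists of the paths of $Y_{xy}$
over unused time intervals of length $\tau$, for all $x,y\in A$ in different blocks. Let
$\Delta_{xy}$ be the increment over such an interval. Put $T_{xy}=\Delta_{xy}/\tau$ in the
Gaussian model and $T_{xy}=\varsigma(\Delta_{xy}/\tau-1)$ in the Poisson model. Put $T_{xy}=0$
within blocks. On $A$ we then have
\[
T=G+\Xi .
\]
Given the labels and all earlier data, the entries of $\Xi$ above the diagonal are independent
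and centered, with variance at most $v=(1+b^2)/\tau$. Hence every projection $\Pi$ of rank at
most $r$ that is determined by earlier data satisfies
\begin{equation}\label{eq:noise}
\E\|\Pi\,\Xi\,\Pi\|_F^2\le 4v\,\E\sum_{x<y}\Pi_{xx}\Pi_{yy}\le 2vr^2 .
\end{equation}

The \emph{cells of side $\ell$} are the intersections of $\Lambda$ with the cubes of the grid
$\ell\Z^d$. If $\ell\le2L$, there are at most $(2L/\ell)^d$ of them.

\subsection{Merging across Scales}

\begin{lemma}\label{lem:step}
Let $\Pi$ be a projection on $\R^A$ of rank at most $r$, determined by earlier data. From a layer
of duration $\tau$ on $A$, one can compute a projection $P\preceq\Pi$ of rank at most $m$ with
\[
\E V(P)\ge\max\big\{\E V(\Pi),\ \E\|\Pi\bX\|_F^2-mab^2\big\}-Cr/\sqrt\tau .
\]
\end{lemma}

\begin{proof}
Let $m'=\min\{m,\operatorname{rank}\Pi\}$. Regard $\Pi T\Pi$ as an operator on the range of
$\Pi$, and let $P$ project onto its $m'$ leading eigenvectors. The columns of $\Pi\bX$ span a
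space of dimension at most $m'$. Choose $P'\preceq\Pi$ of rank $m'$ whose range contains them.
Since $\tr(PT)\ge\tr(P'T)$,
\[
V(P)\ge V(P')-2\sqrt m\,\|\Pi\,\Xi\,\Pi\|_F .
\]
Now $V(P')=\|\Pi\bX\|_F^2-\tr(P'D)$. Because $0\preceq D\preceq ab^2I$, the last trace is at most
both $\tr(\Pi D)$ and $mab^2$. Take expectations and apply \eqref{eq:noise}.
\end{proof}

The loss in Lemma~\ref{lem:step} does not grow with the size of $A$, except through $\tau$. This
is what allows the step to be repeated at every scale.

\begin{theorem}[Merging]\label{thm:merge}
Let $\ell\le L$, $r\ge1$ and $\delta>0$. Suppose that every pair $\{x,y\}$ joining different
blocks has unused observation time at least $\delta J(x-y)$. Let $\Pi$ be determined by earlier
data, and suppose that it is a direct sum of projections of rank at most $r$ on the cells of side
$\ell$. Then one can compute a projection $P\preceq\Pi$ of rank at most $m$ such that
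\[
\frac1n\E\|P\bX\|_F^2\ \ge\
\max\Big\{\frac1n\E V(\Pi),\ \frac1n\E\|\Pi\bX\|_F^2-\frac{Ca}{\ell^d}\Big\}
-\frac{Cr}{\sqrt\delta}\,\ell^{-(d-\alpha)/2}.
\]
\end{theorem}

\begin{proof}
Let $\ell_j=2^j\ell$ for $0\le j\le j^*$, where $j^*$ is the first index with $\ell_{j^*}\ge L$.
At level $j$, use a layer of duration $\tau_j=\frac\delta2\ell_j^{-d-\alpha}$ on each cell of side
$\ell_j$. A pair that first lies in a common cell at level $j$ is at distance less than $\ell_j$.
The total time used on this pair is therefore at most
\[
\sum_{i\ge j}\tau_i\le\delta\ell_j^{-d-\alpha}\le\delta J(x-y).
\]

At level $0$, apply Lemma~\ref{lem:step} to the given projection on each cell. The sum of the
expected scores is then at least $n$ times the maximum in the statement, less
$Cn\ell^{-d}r/\sqrt{\tau_0}$. At level $j\ge1$, apply the lemma on each cell to the direct sum of
the projections on its subcells. This sum has rank at most $2^dm$. By the first term of the
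maximum in Lemma~\ref{lem:step}, the sum of the expected scores falls by at most
$Cn\ell_j^{-d}/\sqrt{\tau_j}$. Since $\alpha<d$, the total loss is at most
\[
Cnr\sum_{j\ge0}\frac{\ell_j^{-d}}{\sqrt{\tau_j}}
\le\frac{Cnr}{\sqrt\delta}\sum_{j\ge0}\ell_j^{-(d-\alpha)/2}
\le\frac{Cnr}{\sqrt\delta}\,\ell^{-(d-\alpha)/2}.
\]
At level $j^*$ there is a single cell. Its projection $P$ satisfies $\|P\bX\|_F^2\ge V(P)$.
\end{proof}

\subsection{Removing Side Information via Mutual Information}

We use the I-MMSE relation in the following form; see \cite{gsv05} for the Gaussian case and
\cite{gsv08} for the Poisson case. Let $\mathcal L_u$ denote the first $u$ units of time of a
layer of duration $\tau$. Let $\cF$ be any data that are conditionally independent of the layer
given the labels. Then
\begin{equation}\label{eq:immse}
I(\bX;\mathcal L_\tau\mid\cF)=\int_0^\tau\sum_{\{x,y\}}
\E\Big[\Phi(U_{xy})-\Phi\big(\E[U_{xy}\mid\cF,\mathcal L_u]\big)\Big]\,du ,
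\end{equation}
where the sum is over the pairs in the layer. Here $\Phi(s)=s^2/2$ in the Gaussian model, and
$\Phi(s)=(1+\varsigma s)\log(1+\varsigma s)$ in the Poisson model. On the relevant range, $\Phi$
is bounded and $\Phi''\ge1/(1+b^2)$.

\begin{theorem}[Removal of Side Information]\label{thm:remove}
Let $0<\delta\le1$. Let $\bZ$ be any side information that is conditionally independent of the
observations inside $\Lambda$ given $\bX$. Put $\mathcal I=I(\bZ;\bY^{t+\delta}\mid\bY^t)$. Then
for every $\ell\le L$,
\[
\frac1n\E\big\|\E[\bX\mid\bY^t,\bZ]\big\|_F^2\le
\rho_L(t+\delta)+\frac{C}{\sqrt\delta}\,\ell^{-(d-\alpha)/2}
\Big(1+\sqrt{\ell^d\,\mathcal I/n}\Big).
\]
\end{theorem}

\begin{proof}
Take the blocks to be single sites. Beyond $\bY^t$, observe a layer $\mathcal L_\tau$ of duration
$\tau=\frac\delta2\ell^{-d-\alpha}$ on every cell of side $\ell$. This leaves unused time at least
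$\frac\delta2J(x-y)$ on each pair. Put
\[
K^u=\E[\bX\bX^T\mid\bY^t,\mathcal L_u],\qquad
\widetilde K^u=\E[\bX\bX^T\mid\bY^t,\mathcal L_u,\bZ].
\]
By the chain rule and conditional independence,
\[
\mathcal I\ge I(\bZ;\mathcal L_\tau\mid\bY^t)
=I(\bX;\mathcal L_\tau\mid\bY^t)-I(\bX;\mathcal L_\tau\mid\bY^t,\bZ).
\]
Apply \eqref{eq:immse} to both terms and use the lower bound on $\Phi''$. We obtain a
deterministic $u\in[0,\tau]$ for which
\begin{equation}\label{eq:close}
\sum_A\E\,e_A^2\le C\mathcal I/\tau,\qquad
e_A^2=\sum_{x\ne y\in A}(\widetilde K^u_{xy}-K^u_{xy})^2,
\end{equation}
where $A$ ranges over the cells.

Write $\phi(K)$ for the sum of the $m$ largest eigenvalues of a positive semidefinite matrix $K$.
A subscript $A$ denotes restriction to the cell $A$. The diagonals of $K^u$ and $\widetilde K^u$
differ by at most $b^2$, so the variational formula for $\phi$ gives
\[
\phi(K^u_A)\ge\phi(\widetilde K^u_A)-\sqrt m\,e_A-mb^2 .
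\]
Let $M=\E[\bX\mid\bY^t,\mathcal L_u,\bZ]$. Then $\widetilde K^u_A\succeq M_AM_A^T$, and the matrix
on the right has rank at most $m$. Hence $\phi(\widetilde K^u_A)\ge\|M_A\|_F^2$.

Let $\Pi$ be the direct sum over cells of the projections onto the $m$ leading eigenvectors of
$K^u_A$. It does not depend on $\bZ$. Sum over the cells, and use \eqref{eq:close} and the
Cauchy--Schwarz inequality:
\[
\E\|\Pi\bX\|_F^2=\sum_A\E\,\phi(K_A^u)\ge
\E\big\|\E[\bX\mid\bY^t,\bZ]\big\|_F^2-C\sqrt{n\ell^{-d}\,\mathcal I/\tau}-Cn\ell^{-d}.
\]
Now apply Theorem~\ref{thm:merge} with $a=1$, $r=m$ and $\delta/2$ in place of $\delta$. The
resulting projection is determined by $\bY^{t+\delta}$, so \eqref{eq:rho} completes the proof.
\end{proof}

\section{Discussion}

For power-law interactions with $\alpha<d$, an arbitrarily small amount of side information
changes the limiting performance for at most countably many values of $t$. The optimal
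performance can also be reached efficiently. In particular, these spatial block models have no
hard phase, however many communities they have.

Our results leave three questions open. First, the losses in Theorem~\ref{thm:merge} are not
summable when $\alpha\ge d$, and the method does not apply to finite-range kernels. The question
of \cite{abs} and the conjecture of \cite{elalaoui} remain open in that case. Second, we show
that $\rho(t_c)=0$, but we do not decide whether $\theta(t_c)=0$. A first-order transition would
make $\theta(t_c)$ positive. Third, Theorem~\ref{thm:critical}(b) bounds the subcritical response
by a power of $h$, but it does not show that the response is linear.

\appendix

\section{Proofs of Results in Section~\ref{sec:formulas}}

\subsection{Proof of Theorem~\ref{thm:limit}}\label{app:limit}

When $t=0$ we have $K_L=(\tr\Sigma)I$. Then $\rho(0)=q(0)=0$ and we may take $\widehat K=0$.
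Assume from now on that $t>0$.

\paragraph{The limit of $\rho_L$.}
Fix integers $\ell,k\ge1$ and $r\ge m$. Take the blocks to be the cells of side $\ell$. On each
complete block, compute the posterior correlation matrix from the observations inside that block,
and take the projection onto its $r$ leading eigenvectors. Use the zero projection on incomplete
blocks. Let $\Pi$ be the direct sum. Then $n^{-1}\E\|\Pi\bX\|_F^2\to\rho_{\ell,r}(t)$ as
$L\to\infty$.

On each cell of side $k\ell$, the projection $\Pi$ has rank at most $rk^d$. We apply
Theorem~\ref{thm:merge} with these cells, with $a=\ell^d$ and with $\delta=t/2$. It gives a
projection $P\preceq\Pi$ of rank at most $m$ such that
\begin{equation}\label{eq:star}
\liminf_L\rho_L(t)\ge\liminf_L\frac1n\E\|P\bX\|_F^2\ge
\rho_{\ell,r}(t)-Ck^{-d}-Crt^{-1/2}k^{(d+\alpha)/2}\ell^{-(d-\alpha)/2}.
\end{equation}
For $k=\lceil\ell^{(d-\alpha)/(3d+\alpha)}\rceil$, the two error terms add up to at most
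$C(1+rt^{-1/2})\ell^{-\beta}$. Letting $\ell\to\infty$ gives
$\liminf_L\rho_L\ge\limsup_\ell\rho_{\ell,r}$. Since $\rho_{L,r}\ge\rho_L$, it follows that
\begin{equation}\label{eq:allr}
\lim_{L\to\infty}\rho_{L,r}(t)=\rho(t)\quad\text{for every }r\ge m .
\end{equation}
The case $r=m$ gives \eqref{eq:formula}.

Each $\rho_\ell$ is nondecreasing in $t$. It is also continuous on $(0,\infty)$. Indeed, it is a
supremum of expectations of uniformly bounded functions, under a law that is continuous in total
variation. By \eqref{eq:formula}, $\rho$ is lower semicontinuous and nondecreasing, and hence
left-continuous. Finally, $\rho\le\tr\Sigma=\rho_1$. Taking $\ell=1$ in \eqref{eq:star}, and
letting $t\to\infty$ and then $k\to\infty$, gives $\rho(t)\to\tr\Sigma$.

\paragraph{The estimator.}
Take $r=m$, and choose $k$ as above. Let $\Pi$ and $P$ be the resulting projections. Half of the
observation time between blocks is still unused. Observe one more layer $T$, of duration
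$\frac t2L^{-d-\alpha}$, on all of $\Lambda$, and set
\[
\widehat K=PTP .
\]
Define
\[
\eps_\ell=|\rho_\ell(t)-\rho(t)|+C(1+t^{-1/2})\ell^{-\beta},\qquad
[A]=\frac1n\big(\E\|A\|_F^2\big)^{1/2}.
\]
Note that $\eps_\ell\to0$ as $\ell\to\infty$. Below, $o(1)$ refers to $L\to\infty$ with $\ell$
fixed. We have $\widehat K-P\bX\bX^TP=P\Xi P-PDP$. By \eqref{eq:noise} and $\alpha<d$,
\begin{equation}\label{eq:Khat}
[\widehat K-P\bX\bX^TP]\le\frac Cn\big(t^{-1/2}L^{(d+\alpha)/2}+\ell^d\big)=o(1).
\end{equation}

Let $P^+\succeq P$ be any projection of bounded rank that is determined by the data. By
\eqref{eq:star} and \eqref{eq:allr},
\[
\frac1n\E\|P^+\bX-P\bX\|_F^2=\frac1n\E\|P^+\bX\|_F^2-\frac1n\E\|P\bX\|_F^2\le\eps_\ell+o(1).
\]
By \eqref{eq:star}, the same bound holds with $\Pi$ in place of $P^+$. Recall that
$\|AA^T-BB^T\|_F\le(\|A\|_F+\|B\|_F)\|A-B\|_F$. Together with \eqref{eq:Khat}, this gives
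\begin{equation}\label{eq:two}
[\widehat K-P^+\bX\bX^TP^+]\le2b\sqrt{\eps_\ell}+o(1),\qquad
[\widehat K-\Pi\bX\bX^T\Pi]\le2b\sqrt{\eps_\ell}+o(1).
\end{equation}

Now fix $s\ge1$. Let $P^+$ project onto the span of the range of $P$ and the $s$ leading
eigenvectors of $K_L$. By Jensen's inequality, conditionally on the data, the first bound in
\eqref{eq:two} also holds with $K_L$ in place of $\bX\bX^T$. Moreover,
\[
\|K_L-P^+K_LP^+\|_F^2\le\sum_{i>s}\kappa_i^2\le\frac{(\tr K_L)^2}{s}\le\frac{b^4n^2}{s}.
\]
Letting $L\to\infty$ and then $s\to\infty$, we obtain
\begin{equation}\label{eq:opt}
\limsup_L\,[\widehat K-K_L]\le2b\sqrt{\eps_\ell}.
\end{equation}
This is the claimed accuracy once $\ell$ is large.

\paragraph{The limit of $q_L$.}
We have $\|\Pi\bX\bX^T\Pi\|_F=\|\bX^T\Pi\bX\|_F$. The $m\times m$ matrix $\bX^T\Pi\bX$ is a sum of
bounded i.i.d.\ terms, one for each complete block. Hence $n^{-1}\bX^T\Pi\bX$ converges in $L^2$
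to a deterministic matrix $\Gamma_\ell\succeq0$ with $\tr\Gamma_\ell=\rho_\ell(t)$. By
\eqref{eq:two} and \eqref{eq:opt},
\[
\limsup_L\Big|\sqrt{q_L(t)}-\|\Gamma_\ell\|_F\Big|\le4b\sqrt{\eps_\ell}.
\]
Therefore $q_L(t)$ converges, and
\begin{equation}\label{eq:qGamma}
q(t)=\lim_{\ell\to\infty}\|\Gamma_\ell\|_F^2 .
\end{equation}
The bounds $\rho^2/m\le q\le\rho^2$ follow from $\tr\Gamma_\ell\to\rho(t)$.

\paragraph{Running time.}
For a finite label set, each block posterior is a sum of a bounded number of terms. We store each
projection as an orthonormal basis of its range. The rows $w_x$ of such a basis have bounded
length. A merging step forms the matrix $\sum_{x,y}T_{xy}w_xw_y^T$ on a cell, diagonalizes it,
and updates the rows. In the Gaussian model, level $j$ costs $O(n\ell_j^d)$ operations, for a
total of $O(n^2)$.

In the Poisson model there are $O(n)$ edges in expectation, because $J$ is summable. Each edge
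gets a uniform arrival time and then belongs to at most one layer. The constant part of $T$
contributes a multiple of
\[
\Big(\sum_xw_x\Big)\Big(\sum_xw_x\Big)^T-\sum_{B}\Big(\sum_{x\in B}w_x\Big)\Big(\sum_{x\in B}w_x\Big)^T,
\]
where $B$ ranges over the blocks in the cell. Each of the $O(\log n)$ levels therefore costs $O(n)$
operations in expectation. \qed

\subsection{Proof of Theorem~\ref{thm:side}}

The lower bounds are trivial when $t=0$, so we prove them for $t>0$.

\paragraph{Gaussian side information.}
Let $0<\delta\le1$. By the chain rule and the I-MMSE relation in $h$,
\begin{align*}
I(\bZ^h;\bY^{t+\delta}\mid\bY^t)
&=I(\bX;\bZ^h\mid\bY^t)-I(\bX;\bZ^h\mid\bY^{t+\delta})\\
&=\frac n2\int_0^h\big[\tr Q_L(t+\delta,u)-\tr Q_L(t,u)\big]\,du
\ \le\ \frac{nh}2\tr Q_L(t+\delta,h).
\end{align*}
Write $\mu(t)=\tr Q(t,h)\in(0,b^2]$, and suppose that $hb^2\le1$. Apply Theorem~\ref{thm:remove}
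with $\ell=\lceil(h\mu(t+\delta))^{-1/d}\rceil$ and let $L\to\infty$. This gives
\begin{equation}\label{eq:dagger}
\mu(t)\le\rho(t+\delta)+C\delta^{-1/2}\big(h\,\mu(t+\delta)\big)^\gamma,
\qquad\gamma=\frac{d-\alpha}{2d}.
\end{equation}
Letting $h\to0$ and then $\delta\to0$ shows that $\tr Q(t,0+)\le\rho(t+)$.

For the other direction, work in $\Lambda_\ell$. Let $\Pi$ project onto the $m$ leading
eigenvectors of $K_\ell$, and estimate $\bX$ by $h^{-1/2}\Pi\bZ^h$. The error matrix of this
estimator, per site, is at most $\Sigma-\Gamma_\ell+mI/(h\ell^d)$. The posterior mean minimizes
the error matrix in the Loewner order, so
\[
\Gamma_\ell\preceq Q_\ell(t,h)+\frac m{h\ell^d}I .
\]
Every limit point $\Gamma$ of $(\Gamma_\ell)$ thus satisfies $\Gamma\preceq Q(t,0+)$ and
$\tr\Gamma=\rho(t)$. This proves that $\rho(t)\le\tr Q(t,0+)$. At a continuity point of $\rho$ the
two traces are equal, so $\Gamma=Q(t,0+)$. Then \eqref{eq:qGamma} gives
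$q(t)=\|Q(t,0+)\|_F^2$.

\paragraph{Information from infinity.}
Let $\bZ$ consist of all labels outside $\Lambda$, together with all observations at strength $t$
on pairs that are not contained in $\Lambda$. For $x\in\Lambda$, the quantity
$\E\|\E[X_x\mid\bY^t,\bZ]\|^2$ is at least $\theta(t)$. It is at most $\theta_k(t)$ when $x$ is
farther than $k$ from $\Lambda^c$. Hence
\begin{equation}\label{eq:theta}
\frac1n\E\big\|\E[\bX\mid\bY^t,\bZ]\big\|_F^2\to\theta(t).
\end{equation}
By conditional independence and \eqref{eq:immse}, applied one pair at a time,
\[
I(\bZ;\bY^{t+\delta}\mid\bY^t)\le I(\bX;\bZ)\le Ct\sum_{x\in\Lambda,\,y\notin\Lambda}J(x-y)=o(n).
\]
The last step uses the summability of $J$. In Theorem~\ref{thm:remove}, let $L\to\infty$, then
$\ell\to\infty$, then $\delta\to0$. We obtain $\theta(t)\le\rho(t+)$.

Conversely, let $\bX'$ be the label matrix of an adjacent copy of $\Lambda$. Observing the pairs
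between the two boxes for time $\tau=t(2L)^{-d-\alpha}$ gives a matrix $T=\bX\bX'^T+\Xi$. Given
the labels, the entries of $\Xi$ are independent and centered, with variance at most $C/\tau$.
Let $\Pi$ project onto the $m$ leading eigenvectors of $K_L$, and put
$\widehat{\bX}=n^{-1}\Pi T\bX'\Sigma^{-1}$. Then
\[
\widehat{\bX}-\Pi\bX=\Pi\bX\big(n^{-1}\bX'^T\bX'\,\Sigma^{-1}-I\big)+n^{-1}\Pi\,\Xi\,\bX'\Sigma^{-1}.
\]
The two terms have mean square norms $O(1)$ and $O(1/(n\tau))=O(L^\alpha)$. Both are $o(n)$. Thus
\[
\frac1n\E\|\bX-\widehat{\bX}\|_F^2=\tr\Sigma-\rho_L(t)+o(1).
\]
The estimator $\widehat{\bX}$ is determined by $(\bY^t,\bZ)$, so \eqref{eq:theta} gives
$\theta(t)\ge\rho(t)$. \qed

\section{Proofs of Results in Section~\ref{sec:weak}}

\subsection{Proof of Theorem~\ref{thm:weak}}

Since $\rho(t)\to\tr\Sigma>0$, we have $t_c<\infty$. Left-continuity of $\rho$, together with
$\rho(0)=0$, gives $\rho(t_c)=0$. Parts (a) and (b) now follow from Theorems~\ref{thm:limit} and
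\ref{thm:side}.

It remains to show that $t_c>0$ under Assumption~\ref{as:sym}. We use the information-percolation
argument of \cite{pw,ab}, and include the details. Consider a pair observed for time $\tau$. We
replace its observation by one that reveals $U_{xy}$ with probability $\eta$ and reveals nothing
otherwise. We claim that, for a suitable $\eta$, this cannot decrease
$\E(\E[f\mid\text{data}])^2$ for any bounded function $f$ of the labels.

In the Poisson model, take $\eta=1-e^{-(1+b^2)\tau}$. The original observation can then be
simulated by thinning a Poisson process of rate $1+b^2$, which proves the claim.

In the Gaussian model, take $\eta=e^{4b^4\tau}-1$, with $\tau$ so small that $\eta\le1$. This
number bounds the $\chi^2$-divergence between the output laws for any two values of $U_{xy}$. By
convexity and the Cauchy--Schwarz inequality, it follows that
\[
\operatorname{Var}\big(\E[g(U_{xy})\mid Y_{xy}]\big)\le\eta\operatorname{Var}\big(g(U_{xy})\big)
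\]
for every law of $U_{xy}$ and every bounded $g$. Apply this conditionally on the other
observations $\cF$, with $g(U_{xy})=\E[f\mid\cF,U_{xy}]$. The right side is the conditional gain
from the replacement observation, which proves the claim.

Make this replacement for all pairs in turn. For small $t$, we have $\sum_y\eta_{xy}\le1/2$. The
revealed pairs then form a percolation whose expected cluster size is at most $2$. Given the
revealed data, the labels in different clusters are independent, and the law of each cluster is
invariant under the group in Assumption~\ref{as:sym}. The posterior mean of $U_{xy}$ therefore
vanishes unless $x$ and $y$ lie in the same cluster. Taking $f=U_{xy}$ gives $q_L(t)\le2b^4/n$.
Hence $\rho(t)=0$ for small $t$. \qed

\subsection{Proof of Theorem~\ref{thm:critical}}

\paragraph{Part (a).}
We have $\|K_L\|_F^2\le\kappa_1\tr K_L$. Therefore $q_L(t)\le b^2\rho_L(t)\le b^2\rho_L(t_c)$.
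Now use \eqref{eq:formula} and $\rho(t_c)=0$.

\paragraph{Part (b).}
The bound is trivial if $hb^2>1$, so suppose that $hb^2\le1$. Let $\delta_0=\min\{1,t_c-t\}$ and
$\mu_j=\mu(t+\delta_0(1-2^{-j}))$. Since $\rho$ vanishes up to $t_c$, inequality \eqref{eq:dagger}
gives
\[
\mu_j\le2^{(j+1)/2}A\,\mu_{j+1}^\gamma,\qquad A=C\delta_0^{-1/2}h^\gamma .
\]
Iterate this, using $\gamma<1$ and $\mu_j\le b^2$. We obtain $\mu_0\le CA^{1/(1-\gamma)}$. This is
the claim, because $1/(1-\gamma)=2d/(d+\alpha)$.

\paragraph{Part (c).}
By \eqref{eq:rho}, the expected sum of the leading eigenvalues is nondecreasing in $t$. It
suffices to prove the first bound at $t=t_c$.

Fix a box of side $\ell$. Let $\Pi$ project onto the $r$ leading eigenvectors of $K_\ell$, and put
$S=\|\Pi\bX\|_F^2$. Then $\E S=\E[\kappa_1+\dots+\kappa_r]$. We claim that, for a large enough
constant $C_1$ and every integer $k\ge1$,
\begin{equation}\label{eq:tail}
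\mathbb P(S\ge v_k)<8m\,k^{-d},\qquad
v_k=C_1t^{-1/2}\sqrt{r+\log k}\;(k\ell)^{(d+\alpha)/2}.
\end{equation}

Suppose that this fails for some $k$. In a large box, take the blocks to be the cells of side
$\ell$. Consider a complete cell of side $k\ell$. It contains $k^d$ independent blocks. Block $i$
has its own projection $\Pi_i$, projected labels $F_i=\Pi_i\bX$, and value $S_i=\|F_i\|_F^2$. The
number of blocks with $S_i\ge v_k$ is binomial with mean at least $8m$. By Chebyshev's inequality,
it is at least $2m$ with probability at least $1/2$.

On this event, pick $2m$ such blocks. The $m\times m$ matrices $H_i=F_i^TF_i/S_i$ are positive
semidefinite and have trace one. Hence
\[
\Big\|\sum_iH_i\Big\|_F^2\ge\frac{(2m)^2}m=4m,\qquad\sum_i\|H_i\|_F^2\le2m .
\]
So some pair $i\ne j$ has $\tr(H_iH_j)\ge1/(2m)$. For this pair,
\[
\|\Pi_iG\Pi_j\|_\op^2=\|F_iF_j^T\|_\op^2\ge\frac1mS_iS_j\tr(H_iH_j)\ge\frac{v_k^2}{2m^2}.
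\]

Observe a layer $T$ of duration $\tau=\frac t2(k\ell)^{-d-\alpha}$ on the cell. Choose two
distinct blocks, and unit vectors $u,w$ in the ranges of their projections, so as to maximize
$u^TTw$. Put $f=(u+w)/\sqrt2$. Since $G$ vanishes within blocks,
\[
V(ff^T)=u^TGw\ge\max_{i\ne j}\|\Pi_iG\Pi_j\|_\op-2\max_{i\ne j}\|\Pi_i\Xi\Pi_j\|_\op .
\]
In orthonormal bases, each $\sqrt\tau\,\Pi_i\Xi\Pi_j$ is a standard Gaussian matrix with at most
$r$ rows and at most $r$ columns. Its norm has mean at most $2\sqrt r$ and is a $1$-Lipschitz
function of the entries \cite{ds}. Gaussian concentration therefore bounds the expected maximum of
the $k^{2d}$ norms by $2\sqrt r+2\sqrt{d\log k}$. Consequently,
\[
\E V(ff^T)\ge\frac{v_k}{2\sqrt2\,m}-Ct^{-1/2}\sqrt{r+\log k}\;(k\ell)^{(d+\alpha)/2}.
\]

Do this in every complete cell of side $k\ell$, and use the zero projection on the other cells.
Apply Theorem~\ref{thm:merge} to the direct sum, with $\delta=t/2$ and the first term of the
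maximum. Letting the large box grow, we get
\[
\rho(t)\ge(k\ell)^{-d}\Big(\E V(ff^T)-Ct^{-1/2}(k\ell)^{(d+\alpha)/2}\Big).
\]
If $C_1$ is large enough, the right side is positive. This contradicts $\rho(t_c)=0$, and so
\eqref{eq:tail} holds.

Summing \eqref{eq:tail} over $k=2^j$ gives
\[
\E S\le v_1+8m\sum_{j\ge0}2^{-jd}v_{2^{j+1}}\le Ct^{-1/2}\sqrt r\,\ell^{(d+\alpha)/2}.
\]
The series converges because $(d+\alpha)/2<d$. This is the first bound in (c).

For the second bound, let $A_j=2^{-j/2}(\kappa_1+\dots+\kappa_{2^j})$ for $0\le j\le\log_2n$. If
$2^j\le i<2^{j+1}$, then $\kappa_i\le2^{-j/2}A_j$. Thus
\[
\|K_L\|_F\le\Big(\sum_jA_j^2\Big)^{1/2}\le\sum_jA_j .
\]
By the first bound, each $A_j$ has expectation at most $C'L^{(d+\alpha)/2}$. \qed

\begin{thebibliography}{99}

\bibitem{abs} E.~Abbe, F.~Baccelli, and A.~Sankararaman, ``Community detection on Euclidean
random graphs,'' \emph{Information and Inference}, 2021.

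\bibitem{ab} E.~Abbe and E.~Boix-Adser\`a, ``An information-percolation bound for spin
synchronization on general graphs,'' \emph{Annals of Applied Probability}, 2020.

\bibitem{ammss} E.~Abbe, L.~Massouli\'e, A.~Montanari, A.~Sly, and N.~Srivastava, ``Group
synchronization on grids,'' \emph{Mathematical Statistics and Learning}, 2018.

\bibitem{berger} N.~Berger, ``Transience, recurrence and critical behavior for long-range
percolation,'' \emph{Communications in Mathematical Physics}, 2002.

\bibitem{ds} K.~R. Davidson and S.~J. Szarek, ``Local operator theory, random matrices and Banach
spaces,'' in \emph{Handbook of the Geometry of Banach Spaces}, vol.~1, 2001.

\bibitem{decelle} A.~Decelle, F.~Krzakala, C.~Moore, and L.~Zdeborov\'a, ``Asymptotic analysis of
the stochastic block model for modular networks and its algorithmic applications,''
\emph{Physical Review E}, 2011.

\bibitem{dyson} F.~J. Dyson, ``Existence of a phase-transition in a one-dimensional Ising
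ferromagnet,'' \emph{Communications in Mathematical Physics}, 1969.

\bibitem{elalaoui} A.~El Alaoui, ``Efficient $\Z_2$ synchronization on $\Z^d$ under
symmetry-preserving side information,'' arXiv preprint, 2021.

\bibitem{em} A.~El Alaoui and A.~Montanari, ``On the computational tractability of statistical
estimation on amenable graphs,'' \emph{Probability Theory and Related Fields}, 2021.

\bibitem{garban} C.~Garban and T.~Spencer, ``Continuous symmetry breaking along the Nishimori
line,'' \emph{Journal of Mathematical Physics}, 2022.

\bibitem{gu} Y.~Gu and Y.~Polyanskiy, ``Uniqueness of BP fixed point for the Potts model and
applications to community detection,'' arXiv:2303.14688, 2023.

\bibitem{gsv05} D.~Guo, S.~Shamai, and S.~Verd\'u, ``Mutual information and minimum mean-square
error in Gaussian channels,'' \emph{IEEE Transactions on Information Theory}, 2005.

\bibitem{gsv08} D.~Guo, S.~Shamai, and S.~Verd\'u, ``Mutual information and conditional mean
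estimation in Poisson channels,'' \emph{IEEE Transactions on Information Theory}, 2008.

\bibitem{hutchcroft} T.~Hutchcroft, ``Sharp hierarchical upper bounds on the critical two-point
function for long-range percolation on $\Z^d$,'' \emph{Journal of Mathematical Physics}, 2022.

\bibitem{montanari} A.~Montanari, ``Estimating random variables from random sparse
observations,'' \emph{European Transactions on Telecommunications}, 2008.

\bibitem{ns} C.~M. Newman and L.~S. Schulman, ``One dimensional $1/|j-i|^s$ percolation models:
the existence of a transition for $s\le2$,'' \emph{Communications in Mathematical Physics}, 1986.

\bibitem{nishimori} H.~Nishimori, ``Internal energy, specific heat and correlation function of
the bond-random Ising model,'' \emph{Progress of Theoretical Physics}, 1981.

\bibitem{oo} M.~Okuyama and M.~Ohzeki, ``Existence of a phase transition in the one-dimensional
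Ising spin glass model with long-range interactions on the Nishimori line,'' arXiv preprint.

\bibitem{pw} Y.~Polyanskiy and Y.~Wu, ``Application of the information-percolation method to
reconstruction problems on graphs,'' \emph{Mathematical Statistics and Learning}, 2020.

\bibitem{rmv} G.~Reeves, V.~Mayya, and A.~Volfovsky, ``The geometry of community detection via
the MMSE matrix,'' arXiv:1907.02496, 2019.

\end{thebibliography}

\end{document}
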